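\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\br}{\mathbf R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\op}{\operatorname{Op}}
\newcommand{\lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\wick}{\mathrm{Wick}}
\newcommand{\mn}[1]{\Vert#1\Vert}
\newcommand{\w}[1]{\langle#1\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title{A short proof of the Nirenberg-Treves conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{intro}

This paper concerns the local solvability of a properly supported
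classical pseudo-differential operator $P\in\Psi^m_{cl}(M)$, with
homogeneous principal symbol $p$, on a smooth manifold $M$ of
dimension~$n$. One calls $P$ locally solvable near $x_0\in M$ if there is
a neighborhood of $x_0$ in which $Pu=v$ has a distribution solution for
every $v$ in a subspace of finite codimension in $C^\infty(M)$.

Nirenberg and Treves \cite{nt} conjectured that an operator of principal
type is locally solvable exactly when it satisfies condition $(\Psi)$:
\begin{equation}\label{psi}
\begin{gathered}
\text{for no smooth factor $e\ne0$ does $\im(ep)$ pass from negative to positive}\\
\text{values along an oriented null bicharacteristic of $\re(ep)$.}
\end{gathered}
\end{equation}
The necessity is due to Moyer and H\"ormander, see
\cite[Section~26.4]{ho}. Sufficiency, with a loss of one derivative
relative to the elliptic case, was established by Beals and Fefferman
\cite{bf} for differential operators and by Lerner \cite{ln:2d} in two
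dimensions. Lerner \cite{ln:ex} also showed that the loss can exceed one.
Dencker \cite{de:NT} proved the conjecture, with a loss of two
derivatives, and later lowered the loss to any number greater than $3/2$.
Lerner \cite{ln:cut}, drawing on correspondence with H\"ormander, reached
$3/2$. Further accounts are \cite{ln:bour} and, for systems,
\cite{de:sys}.

We give a short proof of Dencker's theorem \cite[Theorem~1.1]{de:NT}, with
Lerner's value of the loss. The Sobolev spaces are denoted by $H_{(s)}$.

\begin{thm}\label{mainthm}
Let $P\in\Psi^m_{cl}(M)$ satisfy condition $(\Psi)$ near $x_0$, and assume
that $\partial_\xi p(x_0,\xi)\ne0$ whenever $p(x_0,\xi)=0$, $\xi\ne0$.
Then $P$ is locally solvable near $x_0$. More precisely, for every real
$s$ there is a neighborhood of $x_0$ in which $Pu=v$ has a solution
$u\in H_{(s+m-3/2)}$ for all $v$ in a subspace of finite codimension in
$H^{loc}_{(s)}$.
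\end{thm}

The strategy is Dencker's. One reduces to an operator $D_t+if$ and uses as
multiplier a perturbation of the signed distance $\delta$ to the sign
changes of $f$. The $t$ derivative of the multiplier dominates a weight
$\mu$, defined by an infimum over earlier and later times, and $\mu$ must
absorb the negative part of the product of $f$ and the multiplier. The
insight that $(\Psi)$ controls the Hessian of $f$, and the treatment of
cut-offs and lower order terms by commutators, also come from
\cite{de:NT}. The use of the Wick quantization in this problem goes back to
Lerner \cite{ln:coh}. The form of estimate which gives the loss $3/2$, and
the quadratic growth of the weight in $\delta$, are taken from
\cite{ln:cut} and \cite{de:sys}.

The proofs in \cite{de:NT}, \cite{ln:cut} and \cite{de:sys} rest on a
second microlocalization. They build a metric adapted to $f$, cut phase
space into regions where $f$ has different normal forms, and prove a lower
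bound in each region. We replace this by three steps which, as far as we
know, are new.

First, the weight is an infimum of quotients of Lipschitz functions. It is
therefore temperate by inspection, and no comparison of the zero sets at
different times is needed. Second, the multiplier is an explicit linear
interpolation between monotone functions of~$t$. The third step is the main
one. Near each point of phase space, $f$ equals a positive \emph{number}
$\alpha$ times the symbol of the multiplier (with the perturbation frozen
at that point), up to an error of size $\sqrt{\alpha\mu}$. After a wave
packet transform, the lower bound becomes the inequality
\begin{equation}\label{square}
4\alpha\re(\zeta_1\overline{\zeta_2})\ge-|\zeta_1-\alpha\zeta_2|^2,
\qquad \zeta_1,\zeta_2\in\mathbf C.
\end{equation}
The number $\alpha$ cancels, so its dependence on the point is irrelevant.

As a result, the multiplier estimate is proved with three derivatives of
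$f$ and no symbolic calculus. We use no adapted metrics or partitions of
unity, no Fefferman-Phong inequality and no Bony-Chemin spaces. The
reduction to that estimate needs only the standard calculus, G\aa rding's
inequality and the Malgrange division theorem.

In Section~\ref{reduc} we state the multiplier estimate,
Proposition~\ref{mainprop}, and derive Theorem~\ref{mainthm} from it. The
weight and the multiplier are defined in Section~\ref{weight}, and the
approximation of $f$ is proved in Section~\ref{local}. Section~\ref{wick}
contains what we need about Wick operators, and Section~\ref{lower}
completes the proof.

\section{Reduction to a Multiplier Estimate}\label{reduc}

We write $x=(t,y)\in\br\times\br^d$, $\xi=(\tau,\eta)$ and
$w=(y,\eta)\in\br^{2d}$, where $d=n-1$. The $L^2$ norm and inner product
are $\mn u$ and $(u,v)$, and $\w\cdot=1+|\cdot|$. A real function $f(t,w)$
is said to satisfy condition $(\overline\Psi)$ if
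\begin{equation}\label{pcond}
f(s,w)>0\ \text{ and }\ s<t\quad\Longrightarrow\quad f(t,w)\ge0.
\end{equation}

For $0<h\le1$ let $\op(c)=c(t,y,hD_y)$. Our normal form for the adjoint is
\begin{equation}\label{Ldef}
L=hD_t+\op(a+if+hr),\qquad a,f,r\in C_0^\infty(\br^{1+2d}),
\end{equation}
with $a$ and $f$ real. Let $\Phi_t$ be the Hamilton flow of $a(t,\cdot)$
on $\br^{2d}$, starting at $t=0$, and put $\wt c(t,w)=c(t,\Phi_t(w))$ for
any function $c$.

\begin{prop}\label{microprop}
Assume that $\wt f$ satisfies \eqref{pcond} near $(0,w_0)$, and let
$\omega\in C_0^\infty(\br^{1+2d})$ be equal to $1$ near that point. Then
there are $\psi\in C_0^\infty(\br^{1+2d})$ with $\psi(0,w_0)\ne0$ and
positive constants $T_0$, $C$ such that
\begin{equation}\label{microest}
\mn{\op(\psi)v}\le Ch^{-3/2}\mn{\op(\omega)Lv}
+C(T^{1/2}+h^{1/2})\big(\mn v+\mn{hD_tv}\big)
\end{equation}
when $0<h\le1$, $T\le T_0$ and $v\in\mathcal S(\br^n)$ is supported in
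$|t|<T$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Take coordinates with $x_0=0$ and a real cut-off $\kappa$ in the chart,
equal to $1$ near $0$. Then $Q=\kappa P^*\kappa$ is an operator on $\br^n$
with symbol $q+q_1+\cdots$, and $q=\overline p$ near $x=0$. We shall prove
that for every $s$ there is a bounded neighborhood $V$ of $0$ with
\begin{equation}\label{apriori}
\mn u_{(s)}\le C\mn{Qu}_{(s+3/2-m)}+C\mn u_{(s-1/2)},\qquad
u\in C_0^\infty(V).
\end{equation}
By Rellich's theorem, the last term can then be replaced by a finite sum
$\sum|(u,\phi_j)|$ with $\phi_j\in C_0^\infty$. By the Hahn-Banach theorem,
each $v\in H_{(-s)}$ equals $Q^*u_0+\sum\lambda_j\phi_j$ in $V$ for some
$u_0\in H_{(m-s-3/2)}$ and $\lambda_j\in\mathbf C$. Since
$Q^*u_0=P(\kappa u_0)$ near $0$, this gives the theorem.

\emph{Passage to a small parameter.}
Let $\mathcal A$ be the set of families $(A_h)_{0<h\le1}$ of operators such
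that $\mn{A_hu}\le C_lh^l\mn u_{(l)}$ for every real $l$. Split $u$ into
the parts with $h\w\xi\le1$ and $h\w\xi>1$, and take $l=s+1$ and $l=s-1$
respectively. Integration in $h$ then gives
\begin{equation}\label{Ns}
N_s(A_hu)\le C\mn u_{(s)},\qquad\text{where}\quad
N_s(u_h)^2=\int_0^1h^{-2s}\mn{u_h}^2\,\frac{dh}h.
\end{equation}
For symbols $\mathbf c=c_0+hc_1$ and $\mathbf k=k_0+hk_1$ put
\[
\mathbf c\circ\mathbf k=c_0k_0+
h(c_1k_0+c_0k_1-i\partial_\xi c_0\cdot\partial_xk_0).
\]
This product is associative. If
$c_0,c_1\in C_0^\infty(T^*\br^n\setminus0)$, then
$h^{-l}\mathbf c(x,h\xi)$ is bounded in $S^l_{1,0}$ for every $l$. Hence
$\mathbf c(x,hD)\in\mathcal A$, and the calculus \cite[Section~18.1]{ho}
gives
\begin{equation}\label{comp}
\mathbf c(x,hD)\,h^mQ\equiv(\mathbf c\circ\mathbf q)(x,hD)
\mod h^2\mathcal A,\qquad \mathbf q=q+hq_1.
\end{equation}

We claim that for each unit vector $\xi_0$ there is
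$c\in C_0^\infty(T^*\br^n\setminus0)$ with $c(0,\xi_0)\ne0$ such that
\begin{equation}\label{claim}
N_s(c(x,hD)u)\le C\mn{Qu}_{(s+3/2-m)}+CT^{1/2}\mn u_{(s)}
+C_T\mn u_{(s-1/2)}
\end{equation}
when $T$ is small and $u\in C_0^\infty$ is supported in $|x|\le T/4$. Here
$c$ and $C$ do not depend on $T$. Given the claim, choose finitely many
such symbols $c_j$ with $\sum|c_j(0,\xi)|^2>0$ for $|\xi|=1$. Then
$\sum N_s(c_j(x,hD)u)^2=(Su,u)$, where $S\in\Psi^{2s}_{1,0}$ has principal
symbol $\sum\int_0^1h^{-2s}|c_j(x,h\xi)|^2\,dh/h$. This is at least a
positive multiple of $|\xi|^{2s}$ for $x$ near $0$ and large $\xi$. So
G\aa rding's inequality gives
$\mn u_{(s)}^2\le C(Su,u)+C\mn u^2_{(s-1/2)}$ for $u$ supported in a fixed
neighborhood of $0$, and \eqref{apriori} follows when $T$ is small.

If $q(0,\xi_0)\ne0$, we take $c$ supported where $q\ne0$. Then
\eqref{claim} follows from \eqref{Ns} and from \eqref{comp} with
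$\mathbf c=c/q$.

\emph{The normal form.}
Now let $q(0,\xi_0)=0$. After renumbering the coordinates we have
$\partial_\tau q\ne0$ at $(0,\xi_0)$. Write $\xi_0=(\tau_0,\eta_0)$ and
$w_0=(0,\eta_0)$. The Malgrange division theorem \cite[Theorem~7.5.6]{ho}
states that every smooth function is, near $(0,\xi_0)$, the sum of a smooth
multiple of $q$ and a smooth function independent of $\tau$. Using it
twice, we get
\[
e_0q=\tau+a+if,\qquad
e_1q+e_0q_1-i\partial_\xi e_0\cdot\partial_xq=r,
\]
where $a,f,r$ depend only on $(t,w)$, and $a,f$ are real. Moreover
$e_0\partial_\tau q=1$ at $(0,\xi_0)$. Thus, with $\mathbf e=e_0+he_1$,
\[
\mathbf e\circ\mathbf q=\mathbf l:=\tau+a+if+hr\quad\text{and}\quad e_0\ne0
\]
for $(t,w)$ in a neighborhood $\Omega$ of $(0,w_0)$ and $\tau$ in a
neighborhood $J$ of $\tau_0$. Shrinking $\Omega$, we may take
$a,f,r\in C_0^\infty$ and define $L$ by \eqref{Ldef}. We have
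$\overline{e_0}\,p=\tau+a-if$ near $(0,\xi_0)$, and the null
bicharacteristics of $\tau+a$ project to the curves
$t\mapsto(t,\Phi_t(w))$. So \eqref{psi} shows that $\wt f$ satisfies
\eqref{pcond} near $(0,w_0)$.

Take $\vartheta(\xi)\in C_0^\infty(\br^n\setminus0)$ equal to $1$ near
$\xi_0$ and supported where $\tau\in J$. At the zeros of $q$ in
$\Omega\times J$ we have $\tau=-a(t,w)$. Hence we can choose
$\omega\in C_0^\infty(\Omega)$, equal to $1$ near $(0,w_0)$, such that
$\vartheta=1$ near every zero of $q$ in $\supp\omega\times J$. Then
\[
\mathbf c=\vartheta\,(\omega\circ\mathbf e)
+ih\,\omega e_0\,(\partial_\xi\vartheta\cdot\partial_xq)/q
\]
is smooth with compact support, and
$\mathbf c\circ\mathbf q=\vartheta\,(\omega\circ\mathbf l)$. The operator
$\op(\omega)L$ differs from $(\omega\circ\mathbf l)(x,hD)$ by an operator
of norm $O(h^2)$ on $L^2$. By \eqref{comp} we obtain
\begin{equation}\label{normal}
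\op(\omega)L\vartheta(hD)\equiv\mathbf c(x,hD)\,h^mQ\mod h^2\mathcal A.
\end{equation}

We apply Proposition~\ref{microprop} to $v=\theta(t/T)\vartheta(hD)u$,
where $\theta\in C_0^\infty(\,]{-1},1[\,)$ equals $1$ on $[-1/2,1/2]$. The
support of $1-\theta(t/T)$ is disjoint from the ball $|x|\le T/4$. So, by
the calculus, $v-\vartheta(hD)u$ and $hD_t(v-\vartheta(hD)u)$ are of the
form $h^2A_hu$, with families in $\mathcal A$ that depend on $T$. Put
$c=\psi\vartheta$. Then \eqref{microest} and \eqref{normal} give
\begin{multline*}
\mn{c(x,hD)u}\le Ch^{m-3/2}\mn{\mathbf c(x,hD)Qu}\\
+CT^{1/2}\big(\mn{\vartheta(hD)u}+\mn{hD_t\vartheta(hD)u}\big)
+h^{1/2}\sum_j\mn{A_{j,h}u},
\end{multline*}
with finitely many families $A_j\in\mathcal A$ depending on $T$. Now
\eqref{claim} follows from \eqref{Ns}.
\end{proof}

To state the multiplier estimate we recall the Wick quantization, see
\cite{ln:coh}. For $u\in L^2(\br^d)$ and $w=(y,\eta)$ let
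\[
Wu(w)=(2\pi)^{-d/2}(u,\varphi_w),\qquad
\varphi_w(y')=\pi^{-d/4}e^{-|y'-y|^2/2+iy'\cdot\eta}.
\]
By Plancherel's formula, $W$ is an isometry into $L^2(\br^{2d})$. For
$c\in L^\infty(\br^{2d})$ one defines $c^\wick=W^*cW$. This operator has
norm at most $\sup|c|$ and is self-adjoint when $c$ is real. Its Weyl
symbol is
\begin{equation}\label{gauss}
\pi^{-d}\int c(w+z)e^{-|z|^2}\,dz.
\end{equation}

\begin{prop}\label{mainprop}
Let $0<\ve\le1$. Let $f(t,w)$ be real and continuous on
$[-T,T]\times\br^{2d}$ and $C^3$ in $w$. Assume \eqref{pcond} and
\begin{equation}\label{fbounds}
\mn{\partial_w^kf}\le C_0\ve^{k-2},\qquad 0\le k\le3.
\end{equation}
If $T\le T_0$, there is a real Borel function $b(t,w)$ with $|b|\le2/\ve$
such that $B=b^\wick$ satisfies
\begin{equation}\label{mainest}
\ve\int\big(\mn u^2+\mn{Bu}^2\big)\,dt\le
CT\re\int(f^\wick u-\partial_tu,Bu)\,dt
\end{equation}
for $u\in C_0^1(\,]{-T},T[\,,L^2(\br^d))$. For every bounded real function
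$c(w)$ with Lipschitz constant $\lip(c)$ we also have
\begin{equation}\label{commest}
\mn{[B,c^\wick]}\le C\lip(c).
\end{equation}
The positive constants $T_0$ and $C$ depend only on $C_0$ and $d$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{microprop}]
Let $c^w=c^w(t,y,hD_y)$ be the semiclassical Weyl quantization. Let
$O(h^k)$ denote operators on $L^2(\br^d)$ of norm at most $Ch^k$, uniformly
for $|t|\le1$. For compactly supported smooth symbols we have $c^w=O(1)$
and
\begin{gather*}
\op(c)=(c+\tfrac{ih}2\partial_y\cdot\partial_\eta c)^w+O(h^2),\qquad
c_1^wc_2^w=(c_1c_2+\tfrac h{2i}\{c_1,c_2\})^w+O(h^2),\\
[c_1^w,c_2^w]=\tfrac hi\{c_1,c_2\}^w+O(h^3),
\end{gather*}
see \cite[Chapter~4]{zw}. Put $\ve=h^{1/2}$. A unitary dilation in $y$
identifies $c^w$ with the ordinary Weyl quantization of
$c_\ve(w)=c(\ve w)$. With this identification, \eqref{gauss} and Taylor's
formula give
\begin{equation}\label{wickweyl}
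c_\ve^\wick=(c+\tfrac h4\Delta_wc)^w+O(h^2).
\end{equation}

Let $U(t)$ be the unitary solution of $hD_tU+a^wU=0$, $U(0)=1$. If $\wt c$
is independent of $t$, then $\partial_tc+\{a,c\}=0$, and so
$\partial_t(U^*c^wU)=O(h^2)$. Any symbol at a given time can be extended to
other times in this way. This proves Egorov's formula
$U^*c^wU=\wt c^{\,w}+O(h^2)$ for all $c$. Consequently
\[
\mathcal L:=\tfrac ihU^*LU=\partial_t-h^{-1}\wt f^{\,w}+\rho^w+O(h)
\]
for a complex symbol $\rho$ independent of $h$.

Choose $T_0\le1$ and a ball $V_0$ around $w_0$ such that $\wt\omega=1$ and
$\wt f$ satisfies \eqref{pcond} on $[-T_0,T_0]\times V_0$. Take real
functions $\zeta,\chi_0\in C_0^\infty(V_0)$ with $\zeta\ge0$, $\zeta=1$
near $\supp\chi_0$ and $\chi_0(w_0)=1$. Proposition~\ref{mainprop} applies
to $h^{-1}(\zeta\wt f)_\ve$ with $C_0$ independent of $h$, after we
decrease $T_0$. Let $F$ be the Wick quantization of this symbol and $B$ the
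multiplier obtained. We use the real cut-off
\[
\chi(t,w)=\chi_0(w)\exp\int_0^t(\tfrac14\Delta_w\wt f+\re\rho)(s,w)\,ds.
\]
By \eqref{wickweyl} and the calculus,
\begin{align*}
(\partial_t-F)\chi^w-\chi^w\mathcal L
&=\big(\partial_t\chi-\tfrac14\chi\Delta_w\wt f-\chi\rho
+i\{\wt f,\chi\}\big)^w+O(h)\\
&=ig^w+O(h),
\end{align*}
where $g=\{\wt f,\chi\}-\chi\im\rho$ is real.

Since $B=O(\ve^{-1})$, it follows from \eqref{commest} and
\eqref{wickweyl} that $[B,\chi^w]$ and $[B,g^w]$ are $O(\ve)$. Therefore
\[
\chi^wBg^w-g^wB\chi^w=[\chi^w,B]g^w+B[\chi^w,g^w]+[B,g^w]\chi^w=O(\ve),
\]
which gives $|\re(ig^wu,B\chi^wu)|\le C\ve\mn u^2$. Now let $u=U^*v$ and
apply \eqref{mainest} to $\chi^wu$. With norms in $L^2(\br^n)$, we get
\[
\ve\big(\mn{\chi^wu}^2+\mn{B\chi^wu}^2\big)\le
CT\big(\mn{\chi^w\mathcal Lu}+h\mn u\big)\mn{B\chi^wu}+CT\ve\mn u^2,
\]
and hence
$\mn{\chi^wu}\le Ch^{-3/2}\mn{\chi^wU^*Lv}+CT^{1/2}\mn v$. Egorov's formula
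gives $\chi^wU^*=\chi^wU^*\op(\omega)+O(h^2)$, because $\wt\omega=1$ near
$\supp\chi$. It also gives $U^*\op(\psi)=\chi^wU^*+O(h)$ if we choose
$\psi$ with $\wt\psi=\chi$ for $|t|\le T_0$. Since
$\mn{Lv}\le C(\mn v+\mn{hD_tv})$, we obtain \eqref{microest}.
\end{proof}

The rest of the paper proves Proposition~\ref{mainprop}, and makes no use
of the results of this section.

\section{The Weight and the Multiplier}\label{weight}

In this section and the next, $f$ is as in Proposition~\ref{mainprop} with
$C_0=1$. All times lie in $[-T,T]$, and primes denote derivatives in $w$.
We begin with a variant of Dencker's signed distance.

\begin{defn}
Let $X_t=\{w: f(s,w)>0\text{ for some }s\le t\}$, and put
\[
\delta(t,w)=\min\big(\dist(w,\br^{2d}\setminus X_t),\ve^{-1}\big)
-\min\big(\dist(w,X_t),\ve^{-1}\big),
\]
where the distance to the empty set is infinite.
\end{defn}

The sets $X_t$ are open and increase with $t$. Thus $\delta$ is
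non-decreasing in $t$, and it has Lipschitz constant at most $1$ in $w$. By
\eqref{pcond}, $f(t,\cdot)$ is non-negative on $X_t$ and non-positive on
the complement. It therefore vanishes on $\partial X_t$, which is the zero
set of $\delta(t,\cdot)$. Let $\sigma(t,w)$ be $1$ for $w\in X_t$ and $-1$
otherwise, so that $\sigma\delta=|\delta|$ and $\sigma f=|f|$. We have
\begin{equation}\label{ball}
\sigma(t,w)f(t,z)\ge0\qquad\text{when }|z-w|\le|\delta(t,w)|.
\end{equation}
If $|\delta(t,w)|<\ve^{-1}$, then the boundary of this ball contains a
point where $\delta(t,\cdot)$ and $f(t,\cdot)$ both vanish. We call it a
\emph{foot point} of $w$.

\begin{defn}
Put $\ell=1+|\delta(s,w)|+|\delta(t,w)|$ and $R=\ell+|f'(s,w)|$, and define
\[
\mu_-(t,w)=\inf_{s\le t}\frac{\ell^2}R,\qquad
\mu_+(t,w)=\inf_{s\ge t}\frac{\ell^2}R,\qquad \mu=\mu_-+\mu_+.
\]
With $\theta=(t+T)/2T$, the symbol of the multiplier is
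\begin{equation}\label{bdef}
b=\delta+\varrho,\qquad
\varrho=\tfrac14\big(\theta\mu_+-(1-\theta)\mu_-\big).
\end{equation}
\end{defn}

\begin{prop}\label{weightprop}
The functions $\mu$ and $b$ are Borel measurable, and $b$ has Lipschitz
constant at most $2$ in $w$. We have
\begin{gather}
\ve\w\delta^2\le2\mu,\qquad \mu(|f'|+\mu)\le16\w\delta^2,\qquad
|\varrho|\le\min(\mu,\w\delta/2),\label{sizes}\\
\mu(t,w)\le12\,\mu(t,z)\w{w-z}^3,\label{temp}\\
\partial_tb\ge\mu/8T\quad\text{in $\mathcal D'(\,]{-T},T[\,)$ for every $w$.}
\label{dtb}
\end{gather}
\end{prop}

\begin{proof}
The first bound in \eqref{sizes} holds because $\ell\ge\w\delta$ and
$R\le4/\ve$. Taking $s=t$ gives $\mu_\pm\le\ell^2/R\le\ell\le2\w\delta$,
and the other two bounds follow.

The functions $\ell$ and $R$ are at least $1$ and have Lipschitz constants
at most $2$ and $3$ in $w$. Thus $\ell(w)\le2\ell(z)\w{w-z}$ and
$R(z)\le3R(w)\w{w-z}$, which gives \eqref{temp}.

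Both partial derivatives of $(\ell,G)\mapsto\ell^2/(\ell+G)$ have modulus
at most $1$ for $\ell>0$, $G\ge0$. So $\mu_\pm$ have Lipschitz constant at
most $3$ in $w$, which gives the bound for $b$. For the same reason, if $s$
is fixed and $t$ moves from $t_1$ to $t_2>t_1$, then $\ell^2/R$ changes by
at most $\delta(t_2,w)-\delta(t_1,w)$. At the same time, the range of $s$
grows for $\mu_-$ and shrinks for $\mu_+$. It follows that $\delta-\mu_-$
and $\delta+\mu_+$ are non-decreasing in $t$. Like $\delta$, they are
continuous in $w$ and hence Borel measurable. Finally,
\[
b=\tfrac34\delta+\tfrac14\theta(\delta+\mu_+)
+\tfrac14(1-\theta)(\delta-\mu_-).
\]
When we differentiate in $t$, the terms where $\theta$ is differentiated
add up to $\mu/8T$, and the other terms are non-negative measures.
\end{proof}

\section{The Symbol Near a Point}\label{local}

The aim of this section is the following approximation of $f$. All
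constants $C$ in it are absolute.

\begin{prop}\label{approx}
For every $(t,w)$ there is a number $\alpha>0$ such that
\begin{equation}\label{approxest}
\big|f(t,z)-\alpha\big(\delta(t,z)+\varrho(t,w)\big)\big|
\le C\sqrt{\alpha\mu(t,w)}\,\w{z-w}^3,\qquad z\in\br^{2d}.
\end{equation}
\end{prop}

We fix $(t,w)$ and translate so that $w=0$. We write $g(z)=f(t,z)$ and
$\delta(z)=\delta(t,z)$, and let $\mu_\pm$, $\mu$, $\varrho$, $\sigma$
denote the values at $(t,0)$. Put
\[
\Lambda=\w{\delta(0)},\qquad \gamma=|g'(0)|,\qquad E=\sqrt{\gamma\mu}+\mu.
\]
The first lemma is the only one that involves other times than $t$. It
plays the role of the Hessian estimates in Section~5 of the preprint
version of \cite{de:NT}.

\begin{lem}\label{hessian}
We have $\mn{g''(0)}\le CE/\Lambda$.
\end{lem}

\begin{proof}
Let $k=\mn{g''(0)}\le1$, and take a unit vector $v$ with
$g''(0)v\cdot v=\pm k$. Suppose first that the sign is negative. We shall
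show that
\begin{equation}\label{kest}
k\le C\big(\sqrt{\gamma/R}+\ell/R\big)\qquad\text{for every }s\le t.
\end{equation}
Multiplying by $\Lambda\le\ell$ and taking the infimum over $s$, we then
get $k\Lambda\le C(\sqrt{\gamma\mu_-}+\mu_-)\le CE$.

Since $k\le1$, we may assume that $\gamma\le R$ and $R\ge200\ell$. Let
$G=|f'(s,0)|=R-\ell$. Then $\ell<G\le\ve^{-1}$, so the origin has foot
points $z_s$ and $z_t$ at the times $s$ and $t$. The number
\[
r=8\ell+\sqrt{\gamma R}/20
\]
satisfies $|z_s|,|z_t|\le r/8$ and $r\le 9R/100<G/8$. Let $e=f'(s,0)/G$.
Replace $v$ by $-v$ if necessary so that $v\cdot e\ge0$, and put
$z=r(v+e/4)$. Taylor's formula at the origin gives
\[
f(s,z)=f(s,z)-f(s,z_s)\ge Ge\cdot(z-z_s)-\tfrac12(|z|^2+|z_s|^2)
\ge Gr/8-r^2>0.
\]
Hence $g(z)\ge0$ by \eqref{pcond}. On the other hand,
$g''(0)z\cdot z\le-\frac7{16}kr^2$ and
$|g''(0)z_t\cdot z_t|\le\frac1{64}kr^2$. So Taylor's formula also gives
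\[
0\le g(z)-g(z_t)\le2\gamma r-kr^2/5+\ve r^3.
\]
Thus $k\le10\gamma/r+5\ve r$, and \eqref{kest} follows because
$\ve\le1/G\le2/R$.

If $g''(0)v\cdot v=k$, we argue in the same way with $-f$, $s\ge t$ and
$\mu_+$. This is possible because $f(s,z)<0$ implies $g(z)\le0$ when
$s\ge t$.
\end{proof}

Since $\mn{g'''}\le\ve\le2\mu/\Lambda^2$ by \eqref{sizes}, the lemma gives
\begin{equation}\label{taylor}
\mn{g''(z)}\le C\frac E\Lambda\w{z/\Lambda},\qquad
|g'(z)-g'(0)|\le CE\w{z/\Lambda}^2.
\end{equation}
Next we compare $g$ with $\gamma\delta$. Recall that a Lipschitz function
is differentiable almost everywhere, and that its gradient vanishes almost
everywhere on each level set \cite[Section~3.1]{eg}.

\begin{lem}\label{compare}
The function $g_1=g-\gamma\delta$ satisfies
\begin{equation}\label{g1est}
|g_1(0)|\le CE\Lambda,\qquad |g_1(z)-g_1(0)|\le CE\w z^3.
\end{equation}
\end{lem}

\begin{proof}
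We first show that
\begin{equation}\label{grad}
|g_1'(z)|\le CE\w{z/\Lambda}^2\qquad\text{for almost all }z.
\end{equation}
Where $\delta=0$ we have $g_1=0$, so $g_1'=0$ almost everywhere on this
set. Where $|\delta|=\ve^{-1}$ we have $\delta'=0$ almost everywhere, and
$\ve^{-1}\le\Lambda+|z|$. There \eqref{sizes} gives
$|g'(z)|\le\ve^{-1}\le2\mu/(\ve\Lambda)^2\le2E\w{z/\Lambda}^2$.

Now suppose that $0<|\delta(z)|<\ve^{-1}$ and that $\delta$ is
differentiable at $z$. Let $z_0$ be a foot point of $z$, and let $e$ be the
unit vector $(z-z_0)/\delta(z)$. On the segment between $z_0$ and $z$, the
function $\delta$ has the largest possible slope in the direction $e$.
Hence $\delta'(z)=e$. By \eqref{ball}, $\sigma(t,z)g$ attains its minimum
over the ball with center $z$ and radius $|\delta(z)|$ at the boundary
point $z_0$. Hence $g'(z_0)=|g'(z_0)|e$, and
\[
g_1'(z)=g'(z)-g'(z_0)+\big(|g'(z_0)|-|g'(0)|\big)e.
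\]
Since $|z_0|\le2|z|+\Lambda$, we obtain \eqref{grad} from \eqref{taylor}.

By \eqref{grad}, $g_1$ has Lipschitz constant at most $CE\w{r/\Lambda}^2$
in the ball $|z|\le r$. This gives the second bound in \eqref{g1est}. It
gives the first one too if $|\delta(0)|<\ve^{-1}$, since $g_1$ vanishes at
a foot point of $0$. If $|\delta(0)|=\ve^{-1}$, then
$|g_1(0)|\le2\ve^{-2}\le2\ve\Lambda^3\le4E\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{approx}]
Put
\[
\beta=\frac{|g(0)|+\gamma}\Lambda+\frac\mu{\Lambda^2}>0.
\]
Since $\sigma g(0)=|g(0)|$ and $\sigma\delta(0)=\Lambda-1$, we have
\begin{equation}\label{ident}
\beta-\gamma=\frac{\sigma g_1(0)}\Lambda+\frac\mu{\Lambda^2},\qquad
\sigma\big(g(0)-\beta\delta(0)\big)=\beta-\gamma-\frac\mu\Lambda.
\end{equation}
By \eqref{g1est} and the first identity,
\begin{equation}\label{betagamma}
|\beta-\gamma|\le CE\le\gamma/2+C'\mu.
\end{equation}
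We claim that
\begin{equation}\label{betaest}
|g(z)-\beta\delta(z)|\le C\sqrt{\beta\mu}\,\w z^3.
\end{equation}

Suppose that $\beta\ge\mu$. Then $\gamma\le C\beta$ by \eqref{betagamma},
so $E\le C\sqrt{\beta\mu}$. By \eqref{ident}, $g-\beta\delta$ is at most
$CE$ in modulus at the origin. The increments of
$g-\beta\delta=g_1+(\gamma-\beta)\delta$ from the origin are at most
$CE\w z^3$, by \eqref{g1est} and \eqref{betagamma}. This proves
\eqref{betaest} in this case.

Suppose that $\beta\le\mu$. Then $\gamma\le C\mu$ and $E\le C\mu$, so
\eqref{taylor} gives
\begin{equation}\label{tay2}
|g(z)-g(0)-g'(0)\cdot z|\le C\frac\mu\Lambda|z|^2\w{z/\Lambda}.
\end{equation}
Both $\beta$ and $\mu/\Lambda$ are at most $\sqrt{\beta\mu}$. By
\eqref{ident} and \eqref{tay2}, it therefore suffices to prove that
$\gamma\le C\sqrt{\beta\mu}$. If $\Lambda\le2$ this is clear, since
$\gamma\le\beta\Lambda$. If $\Lambda>2$ we use the argument behind
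Glaeser's inequality \cite{gl}. The radius
$r=\frac12\Lambda\sqrt{\beta/\mu}$ is at most $|\delta(0)|$, so
$\sigma g\ge0$ for $|z|\le r$ by \eqref{ball}. Taking $z$ of length $r$ in
the direction of $-\sigma g'(0)$ in \eqref{tay2}, we find
\[
\gamma r\le|g(0)|+C\mu r^2/\Lambda\le C\beta\Lambda.
\]
This is the required bound, and \eqref{betaest} is proved.

It remains to include $\varrho$. By \eqref{sizes}, the number
$\lambda=1+\sigma\varrho/\Lambda$ lies in $[1/2,3/2]$, and
\[
|\delta(z)+\varrho-\lambda\delta(z)|
=\frac{|\varrho|}\Lambda\big|1+\sigma(\delta(0)-\delta(z))\big|
\le\frac\mu\Lambda\w z.
\]
With $\alpha=\beta/\lambda$, the left side of \eqref{approxest} is thus at
most $|g(z)-\beta\delta(z)|+2\beta\mu\w z/\Lambda$. By \eqref{betagamma}
and \eqref{sizes} we have $\beta\mu\le C\mu(\gamma+\mu)\le C\Lambda^2$.
Hence $\beta\mu/\Lambda\le C\sqrt{\beta\mu}$, and \eqref{approxest}
follows.
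\end{proof}

\section{Wick Operators}\label{wick}

The facts in this section are standard. The projection $WW^*$ has the
kernel $(2\pi)^{-d}(\varphi_z,\varphi_w)$, whose modulus is
$(2\pi)^{-d}e^{-|z-w|^2/4}$. For $u\in L^2(\br^d)$ we put
\[
u^\sharp(w)=(2\pi)^{-d}\int\w{z-w}^3e^{-|z-w|^2/4}\,|Wu(z)|\,dz.
\]

\begin{lem}\label{wicklem}
The following holds with constants that depend only on $d$.
\begin{enumerate}
\item[(i)] Let $c\in L^\infty$ and fix $w$. If $|c(z)|\le K\w{z-w}^3$ for
all $z$, then $|Wc^\wick u(w)|\le Ku^\sharp(w)$.
\item[(ii)] If $\mu(w)>0$ is measurable and satisfies \eqref{temp}, then
$\int\mu\,(u^\sharp)^2\,dw\le C\int\mu|Wu|^2\,dw$.
\item[(iii)] If $b$ and $c$ are real, bounded and Lipschitz continuous,
then $\mn{[b^\wick,c^\wick]}\le C\lip(b)\lip(c)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $Wc^\wick u=WW^*(cWu)$, the formula for the kernel gives (i). By
\eqref{temp}, $\sqrt\mu\,u^\sharp$ is bounded by the convolution of
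$\sqrt\mu\,|Wu|$ with the integrable function $C\w z^{9/2}e^{-|z|^2/4}$.
This gives (ii).

For (iii), let $H_c=(WW^*-1)cW$. Then
$H_cu(w)=W(c-c(w))^\wick u(w)$, so $\mn{H_c}\le C\lip(c)$ by (i) and by
(ii) with $\mu=1$. Since $H_b^*H_c=(bc)^\wick-b^\wick c^\wick$, the
commutator equals $H_c^*H_b-H_b^*H_c$.
\end{proof}

\section{The Lower Bound}\label{lower}

We can now estimate the product of $f^\wick$ and the multiplier from below.

\begin{prop}\label{lowerprop}
Let $f$, $\mu$ and $b$ be as in Section~\ref{weight}. For every $t$ and
every $u\in L^2(\br^d)$ we have
\begin{equation}\label{lowerest}
\re(f^\wick u,b^\wick u)\ge-C\int\mu|Wu|^2\,dw,
\end{equation}
where $C$ depends only on $d$.
\end{prop}

\begin{proof}
Since $W$ is an isometry and $\varrho^\wick=W^*\varrho W$, we have
\[
(f^\wick u,b^\wick u)=\int\zeta_1\overline{\zeta_2}\,dw,\qquad
\zeta_1=Wf^\wick u,\qquad \zeta_2=W\delta^\wick u+\varrho Wu.
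\]
Fix $w$, and let $\alpha$ be the number given by
Proposition~\ref{approx}. Then
\[
\zeta_1(w)-\alpha\zeta_2(w)=Wc^\wick u(w),\qquad
c(z)=f(t,z)-\alpha\big(\delta(t,z)+\varrho(t,w)\big).
\]
By \eqref{approxest} and Lemma~\ref{wicklem}(i), this has modulus at most
$C\sqrt{\alpha\mu}\,u^\sharp(w)$. So \eqref{square} gives
\[
\re(\zeta_1\overline{\zeta_2})\ge-C\mu\,(u^\sharp)^2
\]
at the point $w$. This inequality does not contain $\alpha$, and it holds
for every $w$. We integrate it and apply Lemma~\ref{wicklem}(ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{mainprop}]
Let $\delta$, $\mu$ and $b$ be constructed from $f/C_0$ as in
Section~\ref{weight}. Then $|b|\le|\delta|+\w\delta/2\le2/\ve$, and
\eqref{commest} follows from Proposition~\ref{weightprop} and
Lemma~\ref{wicklem}(iii).

Put $I=\iint\mu|Wu|^2\,dw\,dt$. For each $w$, the function
$t\mapsto|Wu|^2$ is non-negative and in $C_0^1(\,]{-T},T[\,)$. Thus
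\eqref{dtb} and Fubini's theorem give
\[
-2\re\int(\partial_tu,Bu)\,dt=-\iint b\,\partial_t|Wu|^2\,dt\,dw
\ge\frac I{8T}.
\]
Together with \eqref{lowerest}, this yields
\[
\re\int(f^\wick u-\partial_tu,Bu)\,dt
\ge\Big(\frac1{16T}-CC_0\Big)I\ge\frac I{32T}
\]
when $T\le T_0=(32CC_0)^{-1}$. Finally, $1+b^2\le4\w\delta^2\le8\mu/\ve$ by
\eqref{sizes}, so
\[
\ve\int\big(\mn u^2+\mn{Bu}^2\big)\,dt
\le\ve\iint(1+b^2)|Wu|^2\,dw\,dt\le8I.
\]
This proves \eqref{mainest}, and with it Theorem~\ref{mainthm}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bf}
R. Beals and C. Fefferman, \emph{On local solvability of linear partial
differential equations}, Ann. of Math. \textbf{97} (1973), 482--498.

\bibitem{de:NT}
N. Dencker, \emph{The resolution of the Nirenberg-Treves conjecture}, Ann.
of Math. \textbf{163} (2006), 405--444. Preprint version:
arXiv:math/0303201.

\bibitem{de:sys}
N. Dencker, \emph{On the solvability of systems of pseudodifferential
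operators}, arXiv:0801.4043.

\bibitem{eg}
L. C. Evans and R. F. Gariepy, \emph{Measure theory and fine properties of
functions}, CRC Press, Boca Raton, 1992.

\bibitem{gl}
G. Glaeser, \emph{Racine carr\'ee d'une fonction diff\'erentiable}, Ann.
Inst. Fourier \textbf{13} (1963), 203--210.

\bibitem{ho}
L. H\"ormander, \emph{The analysis of linear partial differential
operators}, vol. I--IV, Springer, Berlin, 1983--1985.

\bibitem{ln:2d}
N. Lerner, \emph{Sufficiency of condition $(\psi)$ for local solvability in
two dimensions}, Ann. of Math. \textbf{128} (1988), 243--258.

\bibitem{ln:ex}
N. Lerner, \emph{Nonsolvability in $L^2$ for a first order operator
satisfying condition $(\psi)$}, Ann. of Math. \textbf{139} (1994),
363--393.

\bibitem{ln:coh}
N. Lerner, \emph{Energy methods via coherent states and advanced
pseudo-differential calculus}, Multidimensional complex analysis and
partial differential equations, Amer. Math. Soc., Providence, 1997,
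pp.~177--201.

\bibitem{ln:cut}
N. Lerner, \emph{Cutting the loss of derivatives for solvability under
condition $(\Psi)$}, Bull. Soc. Math. France \textbf{134} (2006), 559--631.
arXiv:math/0512455.

\bibitem{ln:bour}
N. Lerner, \emph{The verification of the Nirenberg-Treves conjecture},
S\'eminaire Bourbaki 2005/2006, Expos\'e 960, Ast\'erisque \textbf{311}
(2007), 211--235.

\bibitem{nt}
L. Nirenberg and F. Treves, \emph{On local solvability of linear partial
differential equations, I and II}, Comm. Pure Appl. Math. \textbf{23}
(1970), 1--38 and 459--509; correction, \textbf{24} (1971), 279--288.

\bibitem{zw}
M. Zworski, \emph{Semiclassical analysis}, Graduate Studies in Mathematics
138, Amer. Math. Soc., Providence, 2012.

\end{thebibliography}

\end{document}
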